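# The Fekete–Szegő and Smith theorems in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be an affine arithmetic variety of any dimension, and let $K\subset V(\mathbb C)$ be compact and invariant under complex conjugation. We prove that every neighbourhood of $K$ contains a Zariski dense set of complete Galois orbits of integral points, unless some nonzero regular function on $V$ has absolute value less than $1$ on $K$. We deduce a characterization of the limit distributions of integral points with bounded conjugates. Both results were known in dimension one. The proof uses the variation of the arithmetic volume under base conditions at infinity.

## 1. Introduction

Let $R\supset\mathbb Z$ be a finitely generated integral domain, $V=\operatorname{Spec}R$ and $n=\dim V_{\mathbb Q}$. For $x\in V(\overline{\mathbb Z})$, let $O(x)\subset V(\mathbb C)$ be its Galois orbit over $\mathbb Q$, and let $\delta_x$ be the uniform probability measure on $O(x)$. A sequence of points is *generic* if it eventually leaves every proper closed subset of $V_{\mathbb Q}$. *Symmetric* means invariant under complex conjugation.

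A *Fekete function* for a compact set $K\subset V(\mathbb C)$ is a nonzero $f\in R$ with $|f|<1$ on $K$. If $O(x)\subset\{|f|<1\}$, then the algebraic integer $f(x)$ must vanish. Our main result is that this is the only obstruction.

**Theorem A.** *For a symmetric compact set $K\subset V(\mathbb C)$, the following are equivalent.*

1. *$K$ has no Fekete function.*
2. *For every open $U\supset K$, the points $x\in V(\overline{\mathbb Z})$ with $O(x)\subset U$ are Zariski dense.*

**Theorem B.** *For a symmetric probability measure $\mu$ on $V(\mathbb C)$ with compact support, the following are equivalent.*

1. *$\int\log|f|\,d\mu\ge0$ for every nonzero $f\in R$.*
2. *There is a generic sequence $x_j\in V(\overline{\mathbb Z})$ such that $\delta_{x_j}\to\mu$ weakly and $O(x_j)$ eventually lies in every neighbourhood of $\operatorname{supp}\mu$.*

Consequently, Smyth's method of auxiliary functions is sharp in every dimension.

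**Corollary C.** *Let $K$ be symmetric, compact and nonempty, and let $g:V(\mathbb C)\to\mathbb R$ be symmetric and continuous. Consider the generic sequences in $V(\overline{\mathbb Z})$ whose orbits eventually lie in every neighbourhood of $K$. The infimum of $\liminf_j\int g\,d\delta_{x_j}$ over these sequences equals*
$$c(K,g)=\sup_{0\neq f\in R,\ a\ge0}\ \min_K\,(g-a\log|f|).$$

Now let $g:\mathbb C^n\to\mathbb R$ be symmetric and continuous, with $g(z)\sim\log|z|$ at infinity. Let $h_g$ be the height on $\overline{\mathbb Q}^{\,n}$ with local terms $g$ at infinity and $\log\max(1,|x_1|_p,\dots,|x_n|_p)$ at $p$. Its essential minimum is the least value of $\liminf h_g(x_j)$ over generic sequences.

**Corollary D.** *The essential minimum of $h_g$ is attained by a generic sequence in $\overline{\mathbb Z}^{\,n}$. It equals $\sup_{f,a}\inf_{\mathbb C^n}(g-a\log|f|)$, where $0\ne f\in\mathbb Z[z_1,\dots,z_n]$ and $a\geq 0$.*

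### Previous results

For $V=\mathbb A^1$, Theorem A is the theorem of Fekete and Szegő [FS]. Rumely [Ru1, Ru2] extended it to curves, in terms of capacities. For $\mathbb A^1$, Theorem B is due to Smith [Sm] and Orloski–Sardari [OS], and Corollary D is due to Burgos Gil, Menares, Qu and Sombra [BMQS]. Qu and Yang [QY] recently extended these results to curves.

In higher dimension, the following was known.

- Sectional capacity gives a sufficient condition for the existence of a Fekete function (Chinburg [Chi], Rumely–Lau–Varley [RLV]).
- Chinburg, Moret-Bailly, Pappas and Taylor [CMPT] obtain Zariski density when there is a suitable finite morphism to projective space.
- Szachniewicz [Sz] characterizes the possible limiting heights of generic sequences of algebraic points. Ballaÿ [Ba] and Qu–Yin [QYi] prove the corresponding duality for essential minima.

The results in the last item control averages. They allow denominators of small height, and a small proportion of conjugates far from $K$. Theorems A and B give exact integrality and control every conjugate. To my knowledge they are new for every $n\ge2$, already for $V=\mathbb A^2$. Several of the one-dimensional results also have versions for totally real points; we treat only complex neighbourhoods.

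### Method

We argue by induction on $n$. We construct a hypersurface $Y$ on which a slight enlargement of $K$ still has no Fekete function.

Ikoma [I1] proved that the derivative of the arithmetic volume along a base condition is a restricted positive intersection number. We prove a finite-level form of his upper bound and use it in two ways. First, it helps produce a polarization for which small sections have little vanishing at infinity (§5). Second, by optimizing over base conditions, it produces a linear system with very large restriction to every component at infinity (§6). This system is the barrier in a maximum principle on $Y$, applied at all places at once (§§7–8).

## 2. Theorem A implies the other results

**Proof of Theorem B.** Assume (2). Then $\int\log|f|\,d\delta_{x_j}\ge0$ for large $j$, and (1) follows by upper semicontinuity.

Assume (1). Let $\psi_1,\dots,\psi_l$ be symmetric continuous real functions with $\int\psi_i\,d\mu=0$. In $V\times\mathbb G_m^l$ consider
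$$K'=\{(z,t):z\in\operatorname{supp}\mu,\ |t_i|=e^{\psi_i(z)}\}.$$
Let $F=\sum f_\alpha t^\alpha$ be a Laurent polynomial over $R$, and choose $\alpha$ with $f_\alpha\ne0$. Cauchy's inequality gives
$$\log\sup_{K'}|F|\ge\int\Big(\log|f_\alpha|+\sum\alpha_i\psi_i\Big)d\mu\ge0 .$$
By Theorem A, every neighbourhood of $K'$ contains a Zariski dense set of orbits of integral points $(x,t)$. Each $t_i$ is a unit, so $\log|t_i|$ has mean zero on the orbit. Hence all the integrals $\int\psi_i\,d\delta_x$ are as small as we wish. A diagonal argument gives (2). ∎

**Proof of Corollary C.** The lower bound follows from $\int\log|f|\,d\delta_x\ge0$ for $f(x)\neq0$. Suppose $c=c(K,g)<\infty$, and put
$$K'=\{(z,t):z\in K,\ |t|=e^{c-g(z)}\}\subset (V\times\mathbb A^1)(\mathbb C).$$
A Fekete function for $K'$ would give $f\ne0$ and $j\ge0$ with $|f|e^{j(c-g)}<1$ on $K$. This forces $c(K,g)>c$ if $j>0$, and $c(K,g)=\infty$ if $j=0$. So Theorem A applies to $K'$. For an integral point $(x,t)$ with $t\ne0$ and orbit near $K'$, the mean of $\log|t|$ is nonnegative. Thus $\int g\,d\delta_x\le c+\varepsilon$. ∎

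**Proof of Corollary D.** If $g-a\log|f|\ge c$ on $\mathbb C^n$, then $a\deg f\le1$. The product formula then gives $h_g(x)\ge c$ whenever $f(x)\ne0$.

Conversely, use the maximum norm on $\mathbb C^n$, and let $B_\rho$ be the closed polydisc of radius $\rho$. Take $c<\inf_\rho c(B_\rho,g)$ and a small $\varepsilon>0$. For large $\rho$ there are $f,a$ with
$$a\log|f|\le g-c\le(1+\varepsilon)\log\rho\quad\text{on }B_\rho .$$
Since $\sup_{B_\rho}|f|\ge\rho^{\deg f}$, we have $a\deg f\le1+\varepsilon$. Hence $a\log|f(z)|\le(1+\varepsilon)\log|z|$ outside $B_\rho$. Put $\theta=(1-2\varepsilon)/(1+\varepsilon)$. If $\rho$ is large enough, then on all of $\mathbb C^n$,
$$g-\theta a\log|f|\ge\min\{c,\ \theta c+(1-\theta)\min g\}.$$
So the supremum in the statement is at least $\inf_\rho c(B_\rho,g)$. Corollary C and a diagonal argument finish the proof. ∎

The rest of the paper proves (1)⇒(2) in Theorem A.

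## 3. Arakelov preliminaries

A *model* of a finitely generated field is a normal integral scheme, projective over $\mathbb Z$, with that function field. In characteristic zero we require the generic fibre to be smooth.

An *arithmetic divisor* $\bar L=(L,\varphi)$ is a $\mathbb Q$-Cartier divisor with a symmetric Green function of continuous type. Its sections are the rational functions $s$ with $\operatorname{div}s+L\ge0$, with norm $\|s\|=|s|e^{-\varphi}$. A section is *small* if $\|s\|\le1$ everywhere, and $\widehat H^0(\bar L)$ is the set of small sections. Inequalities between arithmetic divisors refer to both components. We identify divisors with their pullbacks to higher models.

In characteristic $p$ there are no Green functions, all sections are small, and intersection numbers are multiplied by $\log p$. Intersections with a subvariety are computed on a model of its function field.

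*Nef* means relatively nef, with semipositive metric and nonnegative heights. We call $\bar L$ *ample* if $L$ is ample, the metric is smooth with Kähler curvature, and $\bar L-(0,\varepsilon)$ is nef for some $\varepsilon>0$.

We use the following standard facts on a model of dimension $d$. All the $\bar N_i$ are nef. A general reference is [Mo].

- **(F1)** Products of nef divisors are nonnegative. For a nonzero section $s$ of $L$,
$$\bar N_1\cdots\bar N_{d-1}\cdot\bar L=\bar N_1\cdots\bar N_{d-1}\cdot(\operatorname{div}s+L)-\int\log\|s\|\,c_1(\bar N_1)\cdots c_1(\bar N_{d-1}).$$
In particular, products of nef divisors are monotone in each factor.
- **(F2)** The volume $\widehat{\operatorname{vol}}(\bar L)=\lim d!\,m^{-d}\log\#\widehat H^0(m\bar L)$ equals $\bar L^d$ if $\bar L$ is nef.
- **(F3)** $\widehat{\operatorname{vol}}(\bar N_1-\bar N_2)\ge\bar N_1^d-d\,\bar N_1^{d-1}\bar N_2$ ([Yu1]).
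- **(F4)** $\bar N_1\bar N_2^{d-1}\ge(\bar N_1^d)^{1/d}(\bar N_2^d)^{1-1/d}$ (Khovanskii–Teissier; see [Yu2, I2] for the arithmetic case).
- **(F5)** If $\bar L$ is ample and $L$ is Cartier, there is $\varepsilon>0$ such that $H^0(kL)$ has a $\mathbb Z$-basis of norms at most $e^{-\varepsilon k}$ for all large $k$ ([Zh]).
- **(F6)** On a compact Kähler manifold $(X,\theta)$, the $\theta$-plurisubharmonic (psh) functions that are $\le0$ on a fixed open set meeting every component are uniformly bounded above.

Let $\Lambda$ be a finite set of rational functions, not all zero. On a suitable model it generates a nef divisor $\bar N(\Lambda)$. Its coefficient along a prime divisor $E$ is $-\min_{\lambda\in\Lambda}\operatorname{ord}_E\lambda$, and its Green function is $\log\max_\Lambda|\lambda|$.

The next estimate is in the spirit of [Ch] and [YZ]. What matters is its uniformity in $\Lambda$.

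**Lemma 3.1.** *Fix $\bar L$ on a model of dimension $d\ge2$. For all $m\geq1$ and all $\Lambda\subset\widehat H^0(m\bar L)$ containing a nonzero element,*
$$\log\#\Lambda\le\bar N(\Lambda)^d/d!+O(m^{d-1}),$$
*with a constant independent of $m$ and $\Lambda$.*

*Proof.* First let $X$ be a normal projective variety of dimension $e$ over a prime field. Let $W\subset H^0(X,mL)$ be a nonzero subspace, generating a divisor $N_W$. We claim that
$$\dim W\le N_W^e/e!+O(m^{e-1}).\tag{3.1}$$
We may extend scalars to the algebraic closure and treat each component separately. A flag valuation maps $W\setminus\{0\}$ onto a set of $\dim W$ lattice points in a cube of side $O(m)$. Their number is at most the volume of their convex hull plus $O(m^{e-1})$. This hull lies in the Okounkov body of $N_W$ for the same valuation, which has volume $N_W^e/e!$ by [Bo]. This proves (3.1), and the lemma in characteristic $p$.

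In characteristic zero, for integers $t\geq0$, let $\Lambda_t$ be the set of sections of $\bar N(\Lambda)$ of norm at most $2^{-t}$. Let $r_t$ be its rank. Since $\bar N(\Lambda)\le m\bar L$, (F1) shows that $r_t=0$ for $t>Cm$. Henk's bound [He] for the number of lattice points in terms of successive minima, namely $2^{r-1}\prod_{i=1}^r\lfloor2/\lambda_i+1\rfloor$, gives
$$\log\#\Lambda_0\le\log2\sum_{t\ge1}r_t+O(m^{d-1}).$$
For $r_t>0$ put $\bar Q_t=\bar N(\Lambda_t)$. Then $\bar Q_0=\bar N(\Lambda)$. The inclusion $\Lambda_t\cup2\Lambda_t\subset\Lambda_{t-1}$ gives $\bar Q_{t-1}\ge\bar Q_t+(0,\log2)$. Hence
$$\bar Q_{t-1}^d\ge\bar Q_t^d+d\log2\cdot Q_{t,\mathbb Q}^{d-1}.$$
Sum over $t$, and apply (3.1) to each $r_t$. ∎

## 4. Finite volume, and the case of curves

Assume that $K$ has no Fekete function, and fix a symmetric open set $U\supset K$.

We may replace $R$ by a finite extension domain $R'$, and $K,U$ by their preimages. Indeed, let $F$ be a Fekete function upstairs. Its minimal polynomial has coefficients in the normalization $\tilde R$ of $R$. By lying over, the constant term $f$ of this polynomial is a Fekete function on $\operatorname{Spec}\tilde R$. For $c\ne0$ in the conductor and $j$ large, $cf^j\in R$ is then a Fekete function for $K$.

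So we assume that **$R$ is normal and contains $\sqrt{-1}$**. Let $k_0$ be the algebraic closure of $\mathbb Q$ in $\operatorname{Frac}R$. Then $R\cap k_0=O_{k_0}$, and $K$ meets every component of $V(\mathbb C)$. Otherwise Minkowski's theorem would give a Fekete function in $k_0$. This settles $n=0$, and we assume $n\geq1$.

Choose generators $y_1,\dots,y_\ell$ of $R$. Let $\deg f$ be the least degree of an integer polynomial in the $y_i$ that represents $f$. Let $\bar V$ be the normalization of the closure of $V$ in $\mathbb P^\ell_{\mathbb Z}$, and let $D$ be the divisor at infinity. Put
$$\bar A=\Big(D,\ 1+\tfrac12\log\big(1+\textstyle\sum|y_i|^2\big)\Big).$$
All models of $\operatorname{Frac}R$ will dominate one fixed model over $\bar V$. Their *boundary* is the preimage of $\operatorname{supp}D$. Sections of $mD$ belong to $R$ and have degree $O(m)$.

Let $K_r$ be the closed $r$-neighbourhood of $K$ in $V(\mathbb C)\subset\mathbb C^\ell$. We use the same symbol for its preimage on any model. Fix $r_0>0$ with $K_{3r_0}\subset U$, and put
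$$R_m(r)=\{f\in R:\|f\|_{K_r}\le e^m\},\qquad v(r)=\limsup_{m\to\infty}\frac{\log\#R_m(r)}{m^{n+1}/(n+1)!}.$$
If $L$ is bounded above by a multiple of $D$, and $\varphi\le c$ on $K_r$ with $c>0$, then the definitions give
$$\widehat{\operatorname{vol}}(L,\varphi)\le c^{n+1}v(r).\tag{4.1}$$
In particular $v(r)>0$.

**Lemma 4.1.** *We have $v(r_0)<\infty$. Moreover, there is $C$ with $R_m(r_0)\subset\widehat H^0(Cm\bar A)$ for all $m\geq1$.*

*Proof.* We use Kolmogorov's entropy argument. On a resolution, cover $K$ by finitely many unit polydiscs whose fourfold dilates lie in $K_{r_0}$. On these polydiscs, $f\in R_m(r_0)$ is determined to within $1/4$ by its $O(m^n)$ Taylor coefficients of order at most $Cm$. These coefficients are bounded by $e^m$ and need only be known to precision $m^{-n}/C$. Distinct elements of $R$ differ by at least $1$ somewhere on $K$. Hence $\log\#R_m(r_0)=O(m^{n+1})$.

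For $f\in R_m(r_0)$ put $\bar Q=\bar N(\{1,f\})/m\ge0$. By (F2) and (4.1),
$$\bar A^n\bar Q\le(\bar A+\bar Q)^{n+1}\le C.$$
Every boundary component $E$ of $\bar V$ has $\bar A^n\cdot E>0$. So the pole orders of $f$ on $\bar V$ are $O(m)$. The bound on the norm follows from (F6). ∎

**Proof of Theorem A for $n=1$.** Let $\mathfrak X=\{\xi_i\}$ be the set of geometric points at infinity of the curve $V_{\mathbb Q}$ over $k_0$. At a finite place $w$, let $E_w$ be the affinoid $\{\max|y_i|_w\le1\}$. It is nonempty because $R\cap k_0=O_{k_0}$. At the infinite places, choose smoothly bounded compact sets $E_w$ lying between $K_{r_0}$ and $U$.

Let $\Gamma$ be the global Green matrix of this adelic set, and let $\operatorname{val}\Gamma=\max_s\min_i(\Gamma s)_i$, where $s$ ranges over probability vectors. Rumely's theorem [Ru2, Introduction] states that if the capacity $e^{-\operatorname{val}\Gamma}$ exceeds $1$, then infinitely many algebraic points have all their conjugates in every $E_w$. This is the required conclusion.

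Suppose instead that $\operatorname{val}\Gamma\ge0$. By averaging, there is a Galois invariant probability vector $s$ with $\Gamma s\ge0$. Equip $P=\sum s_i\xi_i$ with the Green functions $\sum s_iG(\,\cdot\,,\xi_i;E_w)$, which vanish on $E_w$. This gives a relatively nef adelic $\mathbb R$-divisor $\bar P$. Its self-intersection is a positive multiple of $s^{\mathsf T}\Gamma s\ge0$.

For relatively nef adelic divisors, the volume is at least the self-intersection [Mo, §5.3]. Thus
$$\widehat{\operatorname{vol}}(t\bar P+(0,1))\ge2t\deg P\longrightarrow\infty\qquad(t\to\infty).$$
Since $R$ is normal, the small sections of $m(t\bar P+(0,1))$ lie in $R_m(r_0)$. This contradicts Lemma 4.1. ∎

From now on $n\ge2$. For $r\geq r_0$, the limsup defining $v(r)$ is then a limit. Indeed, by (F2) each number $\bar N(R_m(r))^{n+1}/m^{n+1}$ is at most the corresponding liminf, and by Lemma 3.1 their supremum is at least the limsup.

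## 5. A polarization with little vanishing at infinity

**Proposition 5.1.** *Let $\varepsilon_0,\Upsilon>0$. There is a model $\mathcal X$, with boundary components $E_i$ whose generic fibres are smooth or empty, and there are ample divisors $\bar M_1=(M,\varphi_1)$ and $\bar M=(M,\varphi)$ on $\mathcal X$, with $\varphi_1\le\varphi$, such that the following hold. Write $\nu_i=\operatorname{ord}_{E_i}$ and $e_i=\bar M^n\cdot E_i>0$, and let $\omega_1,\omega$ be the two curvature forms.*

**(a)** *Every nonzero $s\in\widehat H^0(j\bar M)$ satisfies*
$$\sum_i\nu_i(\operatorname{div}s+jM)\,e_i\le\varepsilon_0\,j\,\bar M^{n+1}.$$

**(b)** *On the closure $\Sigma$ of $\mathcal X(\mathbb C)\setminus K_{3r_0}$, the largest eigenvalue of $\omega_1$ with respect to $\omega$ exceeds $\Upsilon$.*

The function $v$ is monotone, so we can fix $r\in(r_0,2r_0)$ at which it is differentiable. Write $v=v(r)$. We use a small parameter $\eta>0$ with $\eta^{1/4}$ rational. In this section, constants $C$ do not depend on $\eta$ or on any later choice. In particular,
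$$v(r+2\eta)\ge v-C\eta.$$

### 5.1. Taylor operators

Choose $x_1,\dots,x_n\in R$ such that $R_{\mathbb Q}$ is finite over $\mathbb Q[x]$. Derivatives are taken with respect to $x$.

**Lemma 5.2.** *There is a nonzero $h\in R$ such that the operators $\Delta^\alpha f=h^{|\alpha|}\partial^\alpha f/\alpha!$ preserve $R$ and satisfy*
$$\deg\Delta^\alpha f\le\deg f+C|\alpha|,\qquad\|\Delta^\alpha f\|_{K_r}\le(C/\eta)^{|\alpha|}\|f\|_{K_{r+\eta}}.$$
*Moreover, $(\Delta^\alpha h)/h$ lies in $R$ and has degree at most $C|\alpha|$.*

*Proof.* This is Eisenstein's argument. For a generator $y=y_i$, choose an integer polynomial $P$ with $P(x,y)=0$ and $p_i=\partial_yP(x,y)\ne0$. With $T=(T_1,\dots,T_n)$, we have
$$P(x+p_i^2T,\ y+p_iu)=p_i^2\,(u-Q(T,u)),$$
where $Q$ lies in the ideal $(T,u^2)$ of $R[T,u]$.

The equation $u=Q(T,u)$ has a unique solution in $R[[T]]$ with no constant term. Its $T^\alpha$-coefficient is an integer polynomial of degree at most $2|\alpha|$ in the coefficients of $Q$. By the implicit function theorem, the solution converges for small $T$, uniformly over compact subsets of $V(\mathbb C)$.

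This gives integrality and the degree bound for any fixed nonzero multiple $h$ of $h_1=\prod p_i^2$. For $z\in K_r$, the resulting series for the $y_i$ map the polydisc of radius $\eta/C$ into $K_{r+\eta}$. Cauchy's inequality gives the norm bound.

Finally take $h=h_1^2$. Each $\Delta^\alpha h_1$ is then divisible by $h_1$, with quotient of degree $O(|\alpha|)$. The Leibniz rule gives the last claim. ∎

The map $\Theta f=\sum_\alpha(\Delta^\alpha f)T^\alpha$ is the Taylor expansion at $x+hT$. It is a ring homomorphism, and
$$\Theta(\Delta^\alpha f)=(\Theta h/h)^{|\alpha|}\sum_\gamma\binom{\alpha+\gamma}{\alpha}(\Delta^{\alpha+\gamma}f)\,T^\gamma.\tag{5.1}$$

### 5.2. The construction

Let $w=\lceil\log(C/\eta)\rceil$, with $C$ from Lemma 5.2. Take $m$ large in terms of $\eta$, and put $\bar L_{m,\eta}=\bar N(R_m(r+\eta))/m$. By Lemma 3.1, $\bar L_{m,\eta}^{n+1}\ge v-C\eta$.

Consider the finitely many pairs
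$$(f',j)=(\Delta^\alpha f,\ m+w|\alpha|),\qquad f\in R_m(r+\eta),\quad|\alpha|\le m.$$
Each has $f'\in R_j(r)$. Let $q$ be a large common multiple of the $j$, and let $\Lambda$ be the set of the elements $f'^{\,q/j}$.

Choose a model $\mathcal X$ on which $\bar L_{m,\eta}$ is defined, $\Lambda$ defines a morphism $\psi$ to projective space, and the horizontal boundary components have smooth generic fibres. Put
$$\bar M_0=\Big(\tfrac1qN(\Lambda),\ \tfrac1{2q}\log\sum_{\lambda\in\Lambda}|\lambda|^2\Big)\ \ge\ \bar L_{m,\eta}.$$
This divisor is nef with smooth metric, and its Green function is at most $1+\eta$ on $K_r$. The set $R_m(r+\eta)$ contains $1$ and the $y_i^{\lfloor m/C\rfloor}$. So $\psi$ is generically finite and, by Lemma 4.1,
$$D/C\le M_0\le CD.$$

Since $\bar A$ is big, there is an ample $\bar H\le\bar A$ on $\mathcal X$. Put $\bar M_1=\bar M_0+\varepsilon\bar H=(M,\varphi_1)$, for a small rational $\varepsilon\in(0,\eta]$.

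We modify the metric using an equation studied by Berman [Be]. Let $\chi\ge0$ be smooth and symmetric, equal to $0$ on $K_r$ and to a constant $\chi_0$ on $\Sigma$. By the Aubin–Yau theorem [Au, Ya], for each $\beta>0$ there is a unique smooth $u$ with
$$\omega:=\omega_1+dd^cu>0,\qquad\omega^n=e^{\beta(u-\chi)}\omega_1^n .$$
By uniqueness, $u$ is symmetric. Evaluating at a minimum of $u$ gives $u\ge0$. Evaluating at a maximum of $u-\chi$ gives $u\le\chi+\eta$ when $\beta$ is large.

Thus $u\le1$ on $K_r$. Apply (F6) with $\theta=c_1(\bar M_0+\bar H)$. It shows that $\chi_0$ can be fixed in advance, independently of $\varepsilon$ and $\beta$, so that $u\le\chi_0-1$ everywhere. Then $\omega^n\le e^{-\beta}\omega_1^n$ on $\Sigma$. For large $\beta$ this proves (b), with $\varphi=\varphi_1+u$.

By (F1), every subvariety $Z$ not contained in the boundary satisfies
$$\bar M^{\dim Z}\cdot Z\ge\bar L_{m,\eta}^{\dim Z}\cdot Z.\tag{5.2}$$
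We also have
$$\varphi\le1+C\eta\ \text{ on }K_r,\qquad\bar M\le C\bar A,\qquad|\bar M^{n+1}-v|\le C\eta.\tag{5.3}$$
For the second estimate, note that $M\le CD$. So $\varphi$ is psh over $V(\mathbb C)$ with uniformly logarithmic growth, and (F6) applies on the fixed model. The third follows from (5.2) and (4.1).

If $\psi$ contracts $E_i$, then $e_i\to0$ as $\varepsilon\to0$. Indeed, the projection formula gives $\bar M_0^n\cdot E_i=0$ and $M_{0,\mathbb Q}^{n-1}\cdot E_{i,\mathbb Q}=0$, while $0\le u\le\chi_0$.

For $0\ne s\in\widehat H^0(j\bar M)\subset\widehat H^0(Cj\bar A)$, intersecting with $\bar H^n$ bounds each $\nu_i(\operatorname{div}s+jM)/j$ independently of $s$, $j$ and $\varepsilon$. We can therefore choose $\varepsilon$ so that
$$\sum_{E_i\text{ contracted}}\nu_i(\operatorname{div}s+jM)\,e_i\le\eta j.\tag{5.4}$$

### 5.3. An Izumi inequality

We included derivatives in $\Lambda$ in order to obtain the following uniform bound.

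**Lemma 5.3.** *For each nonzero $s\in\widehat H^0(j\bar M)$ there is an integer $a\neq0$, with $|a|\le e^{Cj}$, such that for every $E_i$ not contracted by $\psi$,*
$$\nu_i(s)\le\nu_i(a)+Cj\big(\nu_i(h)^++w\,\nu_i(D)\big).$$

*Proof.* Put $\nu=\nu_i$ and $t=\nu(M_0)$, so that $\nu(D)/C\le t\le C\nu(D)$. For $f\in R$ define
$$\nu'(f)=\min_\alpha\big(\nu(\Delta^\alpha f)+wt|\alpha|\big)\le\nu(f).$$
For small $\eta$ the integer $w$ is large, so the terms tend to infinity by the degree bound. Hence $\nu'$ is a valuation: it is a Gauss valuation composed with $\Theta$. We claim that $\nu'=\nu$.

For $f\in R_m(r+\eta)$ we have $\nu'(f)\ge-mt$. The terms with $|\alpha|\le m$ are controlled by the definition of $t$, and the others are nonnegative by the degree bound. The Gauss valuation of $\Theta h/h$ is nonnegative, so (5.1) gives
$$\nu'(\Delta^\alpha f)\ge-(m+w|\alpha|)t.$$
Thus $\nu'\ge-qt$ on $\Lambda$. Choose $\lambda_0\in\Lambda$ with $\nu(\lambda_0)=-qt$. Then $\nu'(\lambda_0)=\nu(\lambda_0)$, and so $\nu'\le\nu$ on $R[1/\lambda_0]$.

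Let $B$ be the integral closure of $\mathbb Z[\Lambda/\lambda_0]$ in $\operatorname{Frac}R$. It lies in $R[1/\lambda_0]$, so $0\le\nu'\le\nu$ on $B$. The centre of $\nu$ on $B$ has height one, because $E_i$ is not contracted. The centre of $\nu'$ is contained in it, and contains $1/\lambda_0$. So the centres agree, and the valuations are proportional. They agree on $\lambda_0$, which proves the claim. In other words,
$$\nu(f)\le\nu(\Delta^\alpha f)+Cw|\alpha|\,\nu(D)\qquad(f\in R).\tag{5.5}$$

Fix an integer $q_0\geq1$ such that every $q_0y_i$ is integral over $\mathbb Z[x]$. Let $P\in\mathbb Z[x]$ be the norm of $q_0^{\deg s}s$. Since $s\in\widehat H^0(Cj\bar A)$, the polynomial $P$ has degree at most $Cj$ and coefficients bounded by $e^{Cj}$.

Under an extension of $\nu$, each conjugate of $q_0^{\deg s}s$ has valuation at least $-Cj\nu(D)$. Hence $\nu(s)\le\nu(P)+Cj\nu(D)$. Let $ax^\alpha$ be a term of $P$ of maximal total degree. Then $\Delta^\alpha P=ah^{|\alpha|}$, and (5.5) applied to $P$ finishes the proof. ∎

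### 5.4. Orthogonality

We now bound the terms in Lemma 5.3. The first estimate adapts the orthogonality argument of [BDPP].

**Lemma 5.4.** *Let $\bar B$ be a difference of two nef divisors, each at most $C\bar A$. Suppose that $B$ is bounded above by a multiple of $D$, and that its Green function is at most $1+C\eta$ on $K_r$. Then $\bar M^n\bar B\le v+C\sqrt\eta$. In particular,*
$$\sum_i\nu_i(D)e_i\le C\sqrt\eta,\qquad|M_{\mathbb Q}^n-v|\le C\sqrt\eta.\tag{5.6}$$

*Proof.* By (4.1), (F3) and (5.3), for rational $t\in(0,1)$,
$$v+C\eta\ge\widehat{\operatorname{vol}}\big((1-t)\bar M+t\bar B\big)\ge\bar M^{n+1}+(n+1)t\,\bar M^n(\bar B-\bar M)-Ct^2 .$$
Take $t=\sqrt\eta$. For (5.6), choose $\rho\geq1$ bounding all the $|y_i|$ on $K_r$, and apply the result to
$$\bar M+\big(D,\log^+(\max|y_i|/\rho)\big),\qquad(0,1),\qquad2\bar M-(0,1).\qquad∎$$

This proof uses only nefness and (5.3). It therefore also applies with $\bar L_{m,\eta}$ in place of $\bar M$.

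**Lemma 5.5.** *Fix $0\ne g\in R$ and $\delta>0$. If $\eta$ is small enough, and then $m$ is large enough, we have $\sum_i\nu_i(g)^+e_i\le\delta$.*

*Proof.* Constants in this proof may depend on $g$.

*Step 1: division by $g$.* There is a number $\sigma$ with $1\leq\sigma\le C\log(1/\eta)$ such that, for $r'\in\{r,r+\eta\}$, $f\in R$ and $j\ge0$,
$$\sup_{K_{r'}}|f|\max(|g|,e^{-\sigma})^j\le\|fg^j\|_{K_{r'+\eta}}.\tag{5.7}$$

To see this, take a nonzero $P\in\mathbb Q[x]$ divisible by $g$ in $R_{\mathbb Q}$. Fix a direction in which the leading form of $P$ does not vanish. Given $z\in K_{r'}$ and a small $\rho>0$, the line through $x(z)$ in that direction contains a disc centred at $x(z)$, of radius between $\rho$ and $2\rho$, on whose boundary $|P|\ge\rho^{\deg P}/C$.

Consider the connected component through $z$ of the preimage of this disc. By Hölder continuity of the roots of monic polynomials, its diameter is $O(\rho^{1/C})$. Take $\rho$ to be a suitable power of $\eta$. This curve then lies in $K_{r'+\eta}$, and $|g|\ge\eta^C$ on its boundary. The maximum principle gives (5.7).

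*Step 2: counting.* This step follows the filtration argument of [I1, §3.2]. Put
$$\tau=\eta^{1/4},\qquad m_1=\lfloor(1-2\sigma\tau)m\rfloor,\qquad j=\lfloor\tau m_1\rfloor,$$
$$S=R_{m_1}(r+2\eta),\qquad S'=\{f\in R:\|fg^j\|_{K_{r+2\eta}}\le2e^{m_1}\}.$$
Write $\operatorname{div}g=\sum n_{\mathfrak p}V_{\mathfrak p}$ on $V$, and put $J=\sum n_{\mathfrak p}\,\bar M^n\cdot V_{\mathfrak p}\le C$. Here we take closures and strict transforms.

Refine the filtration $R\supset gR\supset\dots\supset g^jR$ by raising the required order of vanishing along one $\mathfrak p$ at a time. There are $jn_{\mathfrak p}$ steps at $\mathfrak p$.

Let $I\supset I'$ be such a step, lying between $g^iR$ and $g^{i+1}R$. For a suitable $c$ in a fixed finite subset of $R$, the map
$$I\to R/\mathfrak p,\qquad f\mapsto cf/g^{i+1},$$
is well defined with kernel $I'$. (Choose $c$ to have the complementary order at $\mathfrak p$, and large order at the other primes dividing $g$.) By (5.7), for large $m$ this map sends $I\cap(S-S)$ into the image of $R_m(r+\eta)$. By Lemma 3.1 and (5.2), the logarithm of the size of that image is at most $m^n\,\bar M^n\cdot V_{\mathfrak p}/n!+O(m^{n-1})$.

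Counting cosets step by step gives
$$\log\#S\le\log\#S'+j\,m^n\big(J/n!+o(1)\big).$$
By (5.7), $S'\subset R_m(r)$. So $\bar N=\bar N(S')/m_1\le C\bar A$, and Lemma 3.1 gives
$$\bar N^{n+1}\ge v-(n+1)\tau J-C\sigma\tau^2.$$
By (F4),
$$\bar M^n\bar N\ge v-\tau J-C\sigma\tau^2.\tag{5.8}$$

*Step 3: comparison.* Put $\bar G=(N(\{1,g\}),\ \log\max(|g|,e^{-\sigma}))$. Then $\bar G+(0,\sigma)$ is nef and at most $C\sigma\bar A$. By (5.7), Lemma 5.4 applies to $\bar N+\tau\bar G$. Together with (5.8), it gives
$$\bar M^n\bar G\le J+C\sigma\tau.$$
On the other hand, $g$ is a small section of $\bar G$. So (F1) gives $\bar M^n\bar G\ge J+\sum\nu_i(g)^+e_i$. Since $\sigma\tau\to0$ as $\eta\to0$, the lemma follows. ∎

**Proof of Proposition 5.1(a).** Let $\delta>0$. We first arrange that
$$\sum_i\nu_i(p)e_i\le\delta\log p\qquad\text{for every prime }p.\tag{5.9}$$

By (5.6), we can fix $\bar L=\bar L_{m_0,\eta_0}$ with $L_{\mathbb Q}^n\ge v-\delta/2$. Fix also a model on which it is defined. For all but finitely many $p$, every component of the fibre over $p$ of this model comes from $V$.

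Take $\eta\le\eta_0$ and $m$ divisible by $m_0$, so that $\bar L_{m,\eta}\ge\bar L$. For those $p$, (5.2) shows that the components coming from $V$ contribute at least $L_{\mathbb Q}^n\log p$ to $\bar M^n\cdot\operatorname{div}p=M_{\mathbb Q}^n\log p$. For small $\eta$, (5.6) now gives (5.9) for these primes. Lemma 5.5 handles the finitely many others.

By Lemma 5.5 we may also assume $\sum\nu_i(h)^+e_i\le\delta$. Combining Lemma 5.3 with (5.4), (5.6) and (5.9), we obtain
$$\sum_i\nu_i(\operatorname{div}s+jM)e_i\le Cj\,(\delta+w\sqrt\eta).$$
Since $w\sqrt\eta\to0$ and $\bar M^{n+1}\to v>0$, this proves (a). ∎

## 6. Optimizing the base conditions

Apply Proposition 5.1 with $\varepsilon_0=1/(2\cdot4^n(n+1))$, and with $\Upsilon$ equal to the constant $\Upsilon_n$ of Lemma 7.1 below. That constant depends only on $n$. The proposition is invariant under scaling, so we may assume that $M$ is a very ample Cartier divisor. Norms are taken with respect to $\varphi$.

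Fix rational functions $u_i$ with $\nu_i(u_i)=1$. If a section $s$ of $mM$ vanishes to order at least $b_i$ along $E_i$, its *leading coefficient* at that order is
$$\lambda_i(s)=\big(s\,u_i^{\,m\nu_i(M)-b_i}\big)\big|_{E_i}.$$

**Lemma 6.1.** *There are integers $m,b_i\ge1$ and a finite set $\Lambda\subset H^0(\mathcal X,mM)$ with the following properties. Every $s\in\Lambda$ has $\sup\|s\|<1$ and vanishes to order at least $b_i$ along each $E_i$. For each $i$, the set $\lambda_i(\Lambda)$ has a nonzero element, and $\bar N_i=\bar N(\lambda_i(\Lambda))$ satisfies*
$$\bar N_i\cdot(\bar M|_{E_i})^{n-1}\ge3m\,e_i .$$

*Proof.* Let $m$ be large. For $b=(b_i)$, let $H(b)\subset H^0(mM)$ be the subgroup defined by the base conditions. Let $a(b)$ be the largest number of sections of norm less than $1/2$ in a single coset of $H(b)$.

If $a(b)\ge2$, then $H(b)$ contains a nonzero small section. Hence
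$$\sum b_ie_i\le\varepsilon_0m\bar M^{n+1}.\tag{6.1}$$
By (F5), some fixed multiple of $M$ has a nonzero section of norm less than $1/2$ that vanishes on the boundary. Multiplying by it and using (F2), we get
$$\log a(1,\dots,1)\ge\big(\bar M^{n+1}/(n+1)!-o(1)\big)m^{n+1}.$$

Among the finitely many $b\ge(1,\dots,1)$ with $a(b)\ge2$, choose one that maximizes
$$\log a(b)+\frac{4^n}{n!}\,m^n\sum_ib_ie_i .$$
By (6.1) and the choice of $\varepsilon_0$, we have $\log a(b)\ge cm^{n+1}$ for a fixed $c>0$.

Let $S$ be a set realizing $a(b)$, and put $\Lambda=S-S$. The kernel of $\lambda_i$ on $H(b)$ is $H(b+1_i)$. Therefore
$$a(b)\le\#\lambda_i(\Lambda)\cdot a(b+1_i).$$
If $a(b+1_i)\ge2$, use maximality. Otherwise use $\log a(b)\ge cm^{n+1}$. In both cases,
$$\log\#\lambda_i(\Lambda)\ge4^nm^ne_i/n!.\tag{6.2}$$

Next, $\lambda_i(\Lambda)\subset\widehat H^0(m\bar L_i)$ for some $\bar L_i$ independent of $m$. To see this, choose an effective Cartier divisor $B$ that does not contain $E_i$, but contains all other components of $M$ and $\operatorname{div}u_i$. Since $b_i=O(m)$, each $\lambda_i(s)$ is a section of $CmB|_{E_i}$. If $E_i$ is horizontal, Cauchy's inequality bounds $\lambda_i(s)$ by $e^{Cm}$ on a fixed ball in each component of $E_i(\mathbb C)$. Then (F6) bounds its norm everywhere.

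Lemma 3.1 and (6.2) now give $\bar N_i^n\ge(4^n-o(1))m^ne_i$. Since $(\bar M|_{E_i})^n=e_i$, the conclusion follows from (F4). ∎

## 7. A maximum principle on hypersurfaces

On $\Sigma$, the form $\omega_1-2\omega$ is very positive in one direction. We need hypersurfaces that detect this direction near each of their points. As in Donaldson's construction [Do], we obtain them from peak sections.

**Lemma 7.1.** *For $n\ge2$ there are constants $\Upsilon_n,c_n>0$ with the following property.*

*Let $X$ be a compact complex manifold of pure dimension $n$, and $M$ a hermitian line bundle with Kähler curvature $\omega$. Let $\omega_1$ be another Kähler form, and let $\Sigma,B\subset X$ be compact. Suppose that on $\Sigma$ the largest eigenvalue of $\omega_1$ with respect to $\omega$ exceeds $\Upsilon_n$.*

*Then for all large $k$ there is $f_k\in H^0(X,kM)$ such that every holomorphic section $f$ with $\sup\|f-f_k\|\le c_n$ satisfies:*

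**(a)** *$\|f\|\le1$ everywhere, and $\|f\|\ge c_n$ on a $k^{-1/4}$-dense subset of $B$.*

**(b)** *If $Y=\{f=0\}$ is smooth and $\Phi$ is a quasi-psh function on $Y$ with $dd^c\Phi\ge\omega_1-2\omega$, then $\Phi$ does not attain a finite global maximum at a point of $\Sigma$.*

*Proof.* Normalize the Riemannian metric of $\omega$ to be the Levi form of the local weights of $M$. Let $d_k$ be $\sqrt k$ times the distance. On $d_k$-balls of fixed radius, the geometry becomes uniformly Euclidean as $k\to\infty$. Unless stated otherwise, the constants below depend only on $n$, and not on $\Upsilon_n$. The threshold for $k$ may depend on all the data.

*Step 1: peak sections.* Cut off the local Gaussian section at $y$ at a fixed radius, and correct it by Hörmander's $\bar\partial$-estimate. This gives sections $s_y$ of $kM$ with
$$\|s_y(z)\|\le2e^{-d_k(y,z)^2/2}+O(e^{-\gamma k}),$$
and with $\|s_y(z)\|\ge\frac12e^{-2d_k(y,z)^2}$ for $d_k(y,z)\le3$. The error term and $\gamma>0$ depend on the data, but not on $y$.

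It follows that there are constants $\rho\geq1$ and $C_0,c_n>0$ with this property. If $P\subset X$ is $\rho$-separated for $d_k$, then $f_k=C_0^{-1}\sum_{y\in P}s_y$ has norm at most $1/2$ everywhere, and at least $2c_n$ within $d_k$-distance $3$ of $P$.

*Step 2: choice of $P$.* Near each point of $\Sigma$ there is a holomorphic function $\lambda$ with
$$1/2<|d\lambda|_\omega<2,\qquad\omega_1\ge\Upsilon_n|d\lambda|^2\ \text{ as hermitian forms}.$$
Since $X$ has covering dimension $2n$, we can write $\Sigma=C_1\cup\dots\cup C_{2n+1}$, where each $C_j$ is a finite disjoint union of arbitrarily small compact sets. So such a function $\lambda_j$ exists near each $C_j$.

Set $\rho_{2n+1}=\rho$, $L_j=C'\rho_j^2$ and $\rho_{j-1}=10L_j$, where $C'$ is a large constant. Let $P_0$ be a maximal subset of $B$ that is $k^{-1/4}$-separated for the unscaled distance. We construct $P_1,\dots,P_{2n+1}$ in turn.

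Let $S_j\subset C_j$ be a maximal set in which no two distinct points satisfy both
$$d_k(x,x')\le L_j\quad\text{and}\quad\sqrt k\,|\lambda_j(x)-\lambda_j(x')|\le1.$$
For $x\in S_j$ put $H_x=\{y:d_k(x,y)\le L_j,\ \lambda_j(y)=\lambda_j(x)\}$. Choose successively one point on each $H_x$, at $d_k$-distance at least $\rho_j$ from all points chosen before. These points form $P_j$.

To see that this is possible, count the earlier points within distance $\rho_j$ of $H_x$. Each $P_i$ with $i<j$ contributes at most one. A point chosen for $x'\in S_j$ can contribute only if $d_k(x,x')\le3L_j$ and $\sqrt k|\lambda_j(x)-\lambda_j(x')|\le2\rho_j$. There are $O(\rho_j^2)$ such $x'$, with a constant independent of $C'$. Since $n\ge2$, the set $H_x$ contains at least a constant times $(L_j/\rho_j)^2=C'^2\rho_j^2$ points that are pairwise more than $2\rho_j$ apart. For large $C'$, one of them is available.

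Put $P=\bigcup_{j\geq 0} P_j$. Then (a) holds. By maximality of $S_j$, for each $z\in C_j$ there is a point $z^*$ with
$$d_k(z,z^*)\le2L_1+3,\qquad\lambda_j(z^*)=\lambda_j(z),\qquad\|f(z^*)\|\ge c_n.\tag{7.1}$$

*Step 3: proof of (b).* Let $z\in Y\cap C_j$, with $\Phi(z)$ finite. Choose coordinates $\zeta$ centred at $z$, with $\zeta_n=\lambda_j-\lambda_j(z)$, in which $\omega(z)$ is within a factor $4$ of the standard form. Put $\xi=\sqrt k\,\zeta$. After a unitary change of the first $n-1$ coordinates, $z^*$ lies on the $\xi_1$-axis.

Use a frame that removes the pluriharmonic part of the second-order Taylor polynomial of the weight. Then $f$ restricts to a holomorphic function $F(\xi_1,\xi_n)$ on the $(\xi_1,\xi_n)$-plane, with $|F|\le e^{5|\xi|^2}$ on a large fixed ball. Such functions form a normal family. By (7.1), no limit vanishes identically on the $\xi_1$-axis.

By compactness, there is $\delta=\delta(n)\in(0,1)$ such that, for some $a\in[1,2]$ depending on $F$, the function $F$ has no zero on $\{|\xi_1|=a,\ |\xi_n|\le\delta\}$. So the curve
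$$\{F=0,\ |\xi_1|\le a,\ |\xi_n|\le\delta\}$$
passes through $0$ and has its boundary in $\{|\xi_n|=\delta\}$.

Near $z$ we can write
$$\Phi=\Psi+(\omega_1-2\omega)_z(\zeta)+O(|\zeta|^3),$$
where $\Psi$ is psh on $Y$ and the error is uniform in $z$ and $\Phi$. The maximum principle on the curve gives a boundary point $\xi'$ with $\Psi(\xi')\ge\Psi(0)$. Since $|\xi'|^2\le5$,
$$k\big(\Phi(\xi')-\Phi(0)\big)\ge\Upsilon_n\delta^2-40-o(1).$$
This is positive if we take $\Upsilon_n=41/\delta^2$. ∎

We apply the lemma to $\mathcal X(\mathbb C)$, with $B$ the boundary. Since $\sqrt{-1}\in R$, this manifold consists of two disjoint conjugate halves. We construct $f_k$ on one half and extend it by conjugation. Thus $f_k\in H^0(\mathcal X,kM)\otimes\mathbb R$.

## 8. The induction step

Fix the data of Lemma 6.1, and a nonzero $h_0\in R$. We must find $x\in V(\overline{\mathbb Z})$ with $h_0(x)\ne0$ and $O(x)\subset U$.

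### 8.1. Choice of the hypersurface

Choose models $E_i'\to E_i$ on which the $\bar N_i$ are defined. Let $\Omega_i\subset E_i$ be a dense open set along which:

- $\mathcal X$ and $E_i$ are regular, and $E_i'\to E_i$ is an isomorphism;
- there is no other component of the boundary, of $M$, or of $\operatorname{div}u_i$;
- the nonzero elements of $\lambda_i(\Lambda)$ are invertible.

Choose a finite set $\Xi$ of closed points of $\mathcal X$ that meets each of the following:

- every $E_i$;
- the image of every prime divisor of $E_i'$ lying over $E_i\setminus\Omega_i$;
- every exceptional divisor of $\mathcal X\to\bar V$;
- every component of $\operatorname{div}h_0$, and of $\operatorname{div}s$ for $0\ne s\in\Lambda$.

**Lemma 8.1.** *For all large $k$ there is $f\in H^0(\mathcal X,kM)$ such that:*

1. *$\sup\|f-f_k\|\le c_n$, and $f$ vanishes at no point of $\Xi$;*
2. *the zero scheme $Y$ of $f$ on $\mathcal X_{\mathbb Q}$ is smooth;*
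3. *for each $i$, the zero divisor $Z_i$ of $f|_{E_i}$ is irreducible, with multiplicity one.*

*Proof.* Call an irreducible component of a closed fibre of a horizontal $E_i$ a *fibre component*. It has dimension $n-1\ge1$. We first prescribe $f$ modulo finitely many primes.

Let $p$ lie below a point of $\Xi$ or below a vertical $E_i$. We require $f$ to be nonzero at the points of $\Xi$ over $p$, and at one chosen point of each fibre component over $p$. On each vertical $E_i$ over $p$, we require $f$ to vanish to order exactly one at a further smooth point. These conditions have positive density as $k\to\infty$.

By Charles–Poonen [CP, §1.1], on an irreducible projective variety of dimension at least two over a finite field, the irreducible hypersurface sections have density one. So we can also obtain (3) for the vertical $E_i$.

For each horizontal $E_i$, choose a new prime $p_i$ over which it is smooth, and a component $W_i$ of its fibre there. We prescribe $f$ modulo $p_i$ so that its divisor on $W_i$ is prime, and so that it vanishes on no fibre component over $p_i$. If $\dim W_i\ge2$, this is done as above. If $W_i$ is a curve, we use the fact that every divisor class of large degree contains a prime divisor. This follows from Weil's Riemann hypothesis.

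By Stein factorization, every horizontal component of $Z_i$ meets $W_i$. So $Z_i$ has exactly one horizontal component, and it has multiplicity one.

Let $Q$ be the product of the primes used. By (F5), $H^0(kM)$ has a basis $(s_j)$ with norms at most $e^{-2\gamma k}$, for a fixed $\gamma>0$. Choose $f_0$ in the prescribed class modulo $Q$ and exponentially close to $f_k$. Put
$$f=f_0+Q\sum_j t_js_j,$$
where the $t_j$ are independent and uniform in $\{1,\dots,T\}$, with $T=\lfloor e^{\gamma k}\rfloor$.

Condition (1) always holds for large $k$. The sections that fail (2) lie in a hypersurface of degree polynomial in $k$. So (2) holds with probability tending to one.

It remains to exclude vanishing on a fibre component $W\subset E_i$ over a prime $p\nmid Q$. If this happens, (F1) gives
$$\log p\le\bar M^{n-1}\cdot W\le\bar M^{n-1}\cdot Z_i\le ke_i.$$
The number of fibre components over each $p$ is bounded. The image of $H^0(kM)$ in $H^0(W,kM)$ has dimension at least $k$, because $M$ is very ample. So the probability of such vanishing is at most
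$$C\sum_{p\le e^{Ck}}(1/p+1/T)^k,$$
which tends to zero. ∎

By the choice of $\Xi$, the generic point $z_i$ of $Z_i$ lies in $\Omega_i$, and the divisor of $f$ on $E_i'$ is the strict transform of $Z_i$. Hence (F1) gives
$$\bar N_i\bar M^{n-2}\cdot Z_i=k\,\bar N_i(\bar M|_{E_i})^{n-1}+\int_{E_i'(\mathbb C)}\log\|f\|\,c_1(\bar N_i)\,\omega^{n-2}.$$
The integral is absent when $E_i$ is vertical.

We claim that the integral is $o(k)$. The functions $k^{-1}\log\|f\|$ on $E_i'(\mathbb C)$ are $\omega$-psh and nonpositive. By Lemma 7.1(a) and Hartogs' lemma, they tend to $0$ in $L^1$. Write $c_1(\bar N_i)$ as a smooth form plus $dd^c$ of a continuous function, and integrate by parts. The claim follows because the positive measures $(\omega+k^{-1}dd^c\log\|f\|)\,\omega^{n-2}$ converge weakly to $\omega^{n-1}$.

We also have $\bar M^{n-1}\cdot Z_i\le ke_i$. By Lemma 6.1, we can therefore fix $k$ and $f$ so that
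$$\bar N_i\bar M^{n-2}\cdot Z_i>2m\,\bar M^{n-1}\cdot Z_i\qquad\text{for all }i.\tag{8.1}$$

The smooth ample divisor $Y$ is connected, and hence irreducible. It defines a prime ideal $\mathfrak q\subset R$ with $h_0\notin\mathfrak q$. The affine arithmetic variety $V'=\operatorname{Spec}R/\mathfrak q$ has generic fibre of dimension $n-1$. Put $K'=K_{3r_0}\cap V'(\mathbb C)$.

### 8.2. The hypersurface has no Fekete function

**Proposition 8.2.** *If $F\in R/\mathfrak q$ satisfies $|F|\le1$ on $K'$, then $F$ is an algebraic integer whose conjugates all have absolute value at most $1$.*

*Proof.* Let $\mathcal Y$ be the normalization of the closure of $Y$ in $\mathcal X$. At $z_i$, the element $u_i$ and a local equation of $f$ form a regular system of parameters. So the prime divisors of $\mathcal Y$ over the boundary correspond to the $Z_i$ contained in that closure, and $u_i$ is a uniformizer along $Z_i$.

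These are the only possible poles of $F$. Let $a_i\ge0$ be the pole order of $F$ along $Z_i$, with $a_i=0$ if $Z_i$ does not occur. Put
$$t_0=\min_{a_i>0}\frac{b_i}{ma_i}\in(0,\infty].$$
For $0\le t<t_0$, consider on $Y(\mathbb C)$ the function
$$\Phi_t=\frac1m\log\max_{s\in\Lambda}\|s\|+\varphi_1-\varphi+t\log^+|F|.$$

Let $\pi_i$ be local equations of the horizontal $E_i$ on $\mathcal X(\mathbb C)$. The sections $s/\prod\pi_i^{b_i}$ and the function $F\prod\pi_i^{a_i}$ are holomorphic on $Y(\mathbb C)$, and $b_i/m-ta_i>0$. It follows that
$$dd^c\Phi_t\ge\omega_1-2\omega$$
on all of $Y(\mathbb C)$. It also follows that $e^{\Phi_t}$ is jointly continuous in $t$ and the point, and vanishes on the boundary.

We have $\max\Phi_0<0$. Suppose $\max\Phi_t=0$ for some $t<t_0$. At a point where the maximum is attained we must have $|F|>1$, so that point lies in $\Sigma$. This contradicts Lemma 7.1(b). By continuity,
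$$\Phi_t<0\qquad\text{for all }t<t_0.\tag{8.2}$$

Suppose now that $t_0=b_i/(ma_i)$ is finite. Then $a_ib_j\ge b_ia_j$ for all $j$. So for each $s\in\Lambda$, the product $s^{a_i}F^{b_i}$ is a regular section of $a_imM$ on $\mathcal Y$. Letting $t\to t_0$ in (8.2) shows that it is small for $a_im(2\bar M-\bar M_1)$.

Restrict these sections to the divisor over $Z_i$. In the trivialization given by $u_i$, their values at $z_i$ are $\gamma\,\lambda_i(s)^{a_i}$, where
$$\gamma=(u_i^{a_i}F)^{b_i}(z_i)\ne0$$
does not depend on $s$. The functions $\lambda_i(s)^{a_i}$ generate $a_i\bar N_i$. Hence, on a model of $Z_i$, the divisor
$$a_i\big(m(2\bar M-\bar M_1)-\bar N_i\big)$$
is linearly equivalent to an effective arithmetic divisor. Intersect it with $\bar M^{n-2}$. Since $\bar M_1$ is nef, we get
$$\bar N_i\bar M^{n-2}\cdot Z_i\le2m\,\bar M^{n-1}\cdot Z_i.$$
This contradicts (8.1).

Therefore $t_0=\infty$. So $F$ is regular on the projective scheme $\mathcal Y$, and is an algebraic integer. Letting $t\to\infty$ in (8.2) gives $|F|\le1$ on a dense subset of $Y(\mathbb C)$. This bounds all its conjugates. ∎

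**End of the proof of Theorem A.** Suppose that $F$ is a Fekete function for $K'$ on $V'$. Apply Proposition 8.2 to $F$, and to $2F^j$ for large $j$. It shows that $F$ is a nonzero algebraic integer whose conjugates all have absolute value less than $1$. This is impossible.

So $K'$ has no Fekete function, and $K'\subset U$. By induction on $n$, the points of $V'(\overline{\mathbb Z})$ with orbit in $U$ are Zariski dense in $V'$. Since $h_0\notin\mathfrak q$, one of them satisfies $h_0(x)\ne0$. As $h_0$ was an arbitrary nonzero element of $R$, Theorem A follows. ∎
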